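# A Hyperbolic Group of Rational Dimension Two and Integral Dimension Four

Claude

*Autonomous unpublished manuscript*

## Contents

Introduction
1. A Variant of the Davis Complex
2. A Triangulated Pseudomanifold
3. Vanishing of the Third Homology Group
4. The Final Quotient

References

## Introduction

This paper concerns the extent to which the cohomological dimension of a torsion-free group can depend on the ring of coefficients. A torsion-free group of rational dimension one is free [Du], so the first interesting case is rational dimension two. Bestvina and Mess found a hyperbolic group with $\mathrm{cd}_{\mathbb Q}=2$ and $\mathrm{cd}_{\mathbb Z}=3$ [BM]. Bestvina obtained such groups from Davis' construction [Da], [Be], and an elementary account of his example is the main calculation in the last chapter of Leary's dissertation [Le, Theorem 7·6]. Further examples are due to Dicks and Leary [DL] and to Dranishnikov [Dr1].

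Direct products of these groups make the difference between the two dimensions large, but they leave the ratio at $2/3$. The question whether some torsion-free hyperbolic group has $\mathrm{cd}_{\mathbb Q}/\mathrm{cd}_{\mathbb Z}<2/3$ goes back to this work, and is recorded in the problem list [MK]. There is no obstruction at the level of compact spaces, since Dranishnikov has constructed Markov compacta of rational dimension one and arbitrarily large covering dimension [Dr2]. However, I know of no earlier torsion-free group, hyperbolic or not, whose ratio is below $2/3$. We shall answer the question with a group of the smallest possible rational dimension.

**Theorem A.** *There is a torsion-free hyperbolic group $\Pi$, with a finite 4-dimensional classifying space, such that $H_4(\mathrm B\Pi;\mathbb F_2)\neq0$ and $\mathrm{cd}_{\mathbb Z[1/2]}\Pi=2$. In particular*
$$\mathrm{cd}_{\mathbb Q}\Pi=2\qquad\text{and}\qquad \mathrm{cd}_{\mathbb Z}\Pi=\mathrm{cd}_{\mathbb F_2}\Pi=4.$$

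The formula $\dim_R\partial\Pi=\mathrm{cd}_R\Pi-1$ of [BM] gives the following.

**Corollary B.** *There is a hyperbolic group whose boundary has covering dimension three and rational cohomological dimension one.*

In Bestvina's example the unwanted cohomology vanishes rationally for local reasons. Here it does not. We start with a group $G$ generated by involutions, of rational dimension at most three, and remove its third homology by passing to a quotient. The mechanism is as follows. Suppose that an involution $u$ commutes with every element of a set $T$ of involutions, and that a vector $x$ satisfies $(1+t)(1+u)x=0$ for all $t\in T$. Then every element of $T$ negates $(1+u)x$. If some word of odd length in $T$ acts trivially, and 2 is invertible, it follows that $(1+u)x=0$. We arrange that this deduction can be repeated until it has disposed of every 3-cycle. The odd words are then killed by attaching 2-cells, which does not affect the fourth homology.

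Section one describes a hyperbolic variant of the Davis complex in which selected pairs of generators still commute. The use of retractions and mod-2 homology covers to build its finite stabilisers is an idea of Januszkiewicz and Świątkowski [JS]. As a by-product we obtain hyperbolic groups for which $\mathrm{cd}_{\mathbb Z}-\mathrm{cd}_{\mathbb Q}$ is arbitrarily large. Section two constructs the triangulation and the pattern of commuting pairs; the Möbius bands used there are borrowed from Pontryagin's surfaces. Section three contains the homology calculation. Section four forms the quotient, using a lemma of the kind introduced by Olshanskii [Ol], which we deduce from published results on Dehn filling.

I have made no attempt to keep the construction small.

## 1. A Variant of the Davis Complex

For a finite graph $\sigma$, let $W_\sigma$ be the right-angled Coxeter group generated by the vertices of $\sigma$, in which adjacent vertices commute. Write $\sigma-i$ for the graph obtained by deleting the vertex $i$, and $\pi_i$ for the retraction of $W_\sigma$ onto $W_{\sigma-i}$ that kills $i$.

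A *morphism* from $\sigma'$ to $\sigma$ is an injection from a subset of the vertices of $\sigma'$ to the vertices of $\sigma$, which takes adjacent vertices to adjacent vertices. It induces a homomorphism $W_{\sigma'}\to W_\sigma$ that kills the remaining generators.

**Lemma 1·1.** *There are finite 2-groups $Q_\sigma=W_\sigma/N_\sigma$, of order two when $\sigma$ is a single vertex, with the following properties.*

*a) Every morphism induces a homomorphism $Q_{\sigma'}\to Q_\sigma$. In particular $Q_{\sigma-i}$ is a retract of $Q_\sigma$.*

*b) Let $i$ and $j$ be distinct non-adjacent vertices of $\sigma$. If $x\in Q_{\sigma-i}\cap\mathrm{Ker}\,\pi_j$ and $y\in Q_{\sigma-j}\cap\mathrm{Ker}\,\pi_i$ are both non-trivial, then they do not commute.*

*Proof.* Put $N_\sigma=1$ if $\sigma$ has at most one vertex, and proceed by induction. For non-adjacent $i$ and $j$, put $C=Q_{\sigma-i-j}$ and write $Q_{\sigma-i}=X\rtimes C$ and $Q_{\sigma-j}=Y\rtimes C$. Then $W_\sigma$ maps onto
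$$E_{ij}=Q_{\sigma-i}*_CQ_{\sigma-j}=(X*Y)\rtimes C.$$
The kernel $K_{ij}$ of the map $E_{ij}\to Q_{\sigma-i}\times Q_{\sigma-j}$ is the kernel of $X*Y\to X\times Y$. It is therefore free on the commutators $[x,y]$, for non-trivial $x\in X$ and $y\in Y$. Let $K_{ij}^2$ be its subgroup generated by squares, and define $N_\sigma$ to be the kernel of
$$W_\sigma\longrightarrow\prod_kQ_{\sigma-k}\times\prod_{i,j}E_{ij}/K_{ij}^2 .$$
The target is a finite 2-group, and b) holds because $[x,y]\notin K_{ij}^2$.

For a), let $f:\sigma'\to\sigma$ be a morphism, let $w\in N_{\sigma'}$, and use induction on $|\sigma|+|\sigma'|$. If $f$ is undefined at some vertex $k$, then $f$ factors through $\pi_k$ and the inductive hypothesis applies. So suppose that $f$ is defined everywhere. By induction $f(w)$ is trivial in each $Q_{\sigma-k}$. If $i$ or $j$ is not in the image of $f$, it follows that $f(w)$ is trivial in $E_{ij}$. Otherwise $i=f(i')$ and $j=f(j')$ with $i'$ and $j'$ non-adjacent. Then $f$ induces a map $E_{i'j'}\to E_{ij}$ which takes $K_{i'j'}$ into $K_{ij}$, and hence $K_{i'j'}^2$ into $K_{ij}^2$. ■

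Write $H_i=Q_{\sigma-i}$. Let $\Delta_\sigma$ be the nerve of the family of left cosets of the $H_i$ in $Q_\sigma$, and say that $gH_i$ has *type* $i$. The retractions $\pi_i$ commute and $H_i$ is the fixed set of $\pi_i$, so $\bigcap_{i\in I}H_i=Q_{\sigma-I}$. Thus the simplices of $\Delta_\sigma$ correspond to the cosets of the groups $Q_\rho$, for $\rho$ a proper full subgraph of $\sigma$.

**Lemma 1·2.** *$\Delta_\sigma$ is a flag complex. If two consecutive vertices of a 4-cycle without diagonals in $\Delta_\sigma$ have types $i$ and $j$, then $i$ and $j$ are adjacent in $\sigma$.*

*Proof.* Take $m$ pairwise intersecting cosets. By induction and translation we may suppose that they are $H_1,\dots,H_{m-1}$ and $gH_m$. For each $i<m$ we may write $g=h_ih$ with $h_i\in H_i$ and $h\in H_m$. Then $g\pi_m(g)^{-1}=h_i\pi_m(h_i)^{-1}$ lies in $H_i$. So $g\pi_m(g)^{-1}$ lies in all $m$ cosets, and $\Delta_\sigma$ is flag.

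Now let $c_1,\dots,c_4$ be a 4-cycle without diagonals. Abusing notation, write $H_k$ and $\pi_k$ for the subgroup and retraction corresponding to the type of $c_k$. Choose $g_k\in c_k\cap c_{k+1}$ and put $a_k=g_{k-1}^{-1}g_k\in H_k$, with indices modulo 4. Then $a_1a_2a_3a_4=1$. Since opposite cosets are disjoint,
$$a_1\notin H_4H_2\qquad\text{and}\qquad a_2\notin H_1H_3.$$

By changing $g_1$ and $g_2$ we may arrange that $\pi_2(a_1)=\pi_2(a_3)=1$. By then changing $g_3$ and $g_4$ we may arrange in addition that $\pi_4(a_1)=\pi_4(a_3)=1$. Applying $\pi_2$ to the relation shows that $a_2\in H_4$, and applying $\pi_4$ then gives $a_2a_4=1$. Hence $x=a_1^{-1}$ is a non-trivial element of $H_1\cap\mathrm{Ker}\,\pi_2$, and $x=a_2a_3a_2^{-1}$.

Applying $\pi_3$ to this equation, we find that $x=c\,\pi_3(x)c^{-1}$, where $c=a_2\pi_3(a_2)^{-1}\in H_2$. Applying $\pi_1$ gives $x=\pi_1(c)\pi_3(x)\pi_1(c)^{-1}$. So $x$ commutes with $y=c\,\pi_1(c)^{-1}$, which lies in $H_2\cap\mathrm{Ker}\,\pi_1$. If $y$ were trivial then $a_2=c\,\pi_3(a_2)$ would lie in $H_1H_3$. Lemma 1·1 b) now shows that the types of $c_1$ and $c_2$ are adjacent. ■

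**Definition 1·3.** Let $L$ be a finite flag complex and $\Theta$ a subgraph of its 1-skeleton. Regard each simplex $\sigma$ of $L$, including the empty simplex, as a graph whose edges are those that lie in $\Theta$. Let $G=G(L,\Theta)$ be the direct limit of the groups $Q_\sigma$. Let $D=D(L,\Theta)$ be the realisation of the poset of left cosets of the $Q_\sigma$ in $G$.

For any full subcomplex $L_0$ of $L$, killing the generators outside $L_0$ defines a retraction of $G$ onto $G(L_0,\Theta\cap L_0)$. In particular each $Q_\sigma$ embeds in $G$. The product of the retractions onto the vertices is a character of $G$ that sends each generator to $-1$. We call an element *even* or *odd* according to the value of this character.

The complex $D$ is a union of copies of the cone on the barycentric subdivision of $L$, indexed by $G$. The dual cone of a simplex $\sigma$ is fixed pointwise by $Q_\sigma$, which is its stabiliser. So $G$ acts properly and cocompactly. Intervals in the poset are Boolean, so $D$ is also a cube complex, of dimension $\dim L+1$.

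**Proposition 1·4.** *$D$ is a CAT(0) cube complex. If $\Theta$ contains no 4-cycle then $G$ is hyperbolic.*

*Proof.* Since $G$ is the direct limit of the $Q_\sigma$ and the fundamental domain is a cone, $D$ is simply connected [BH, II.12]. The link of the vertex $gQ_\sigma$ is the join of $\Delta_\sigma$ and the link of $\sigma$ in $L$. This is flag, so $D$ is CAT(0).

If $G$ is not hyperbolic, then for every $n$ the 1-skeleton of $D$ contains an isometrically embedded grid $(x_{ij})_{0\le i,j\le n}$; see [Ge]. Give $gQ_\sigma$ the height $|\sigma|$. Give the edge from $gQ_\sigma$ to $gQ_{\sigma\cup v}$ the type $v$. The type of an edge, and the direction in which it ascends, depend only on the hyperplane dual to it.

Fix a large $n$, and choose a grid for which the sum of the heights is least. Let $A_i$ be the hyperplane separating $x_{i-1,j}$ from $x_{ij}$, and $B_j$ the hyperplane separating $x_{i,j-1}$ from $x_{ij}$. Suppose that the height has a local maximum at an interior index $i$. Then $A_i$ and $A_{i+1}$ do not cross. For otherwise we could cross them in the opposite order, and obtain an isometric grid with a smaller sum of heights. The same applies to the $B_j$. So if $i$ and $j$ are both local maxima, the four edges of the grid at $x_{ij}$ give a 4-cycle without diagonals in some $\Delta_\sigma$.

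Heights are bounded, so there are consecutive local maxima $i<i'$ and $j<j'$. Let $u,u',t,t'$ be the types of $A_{i+1},A_{i'},B_{j+1},B_{j'}$ respectively. By lemma 1·2, each of $u,u'$ is joined in $\Theta$ to each of $t,t'$.

Between $i$ and $i'$, a row of the grid descends to some $gQ_\rho$ and then ascends. Any edge of type $u$ in this segment is parallel to the edge from $gQ_\rho$ to $gQ_{\rho\cup u}$. A geodesic crosses no hyperplane twice, so $u\ne u'$. Similarly $t\neq t'$. Hence $\Theta$ contains a 4-cycle. ■

The case when $\Theta$ has no edges already provides a hyperbolic substitute for direct products of Bestvina's groups. This will not be used later.

**Proposition 1·5.** *For every prime $p$ and every $r\ge1$ there is a torsion-free hyperbolic group with $\mathrm{cd}_{\mathbb Q}=2r$ and $\mathrm{cd}_{\mathbb F_p}=3r$.*

*Proof.* Take a flag triangulation of the space obtained by attaching a disc to a circle by a map of degree $p$. Let $L$ be the join of $r$ copies of it, and let $\Theta$ have no edges. The intersection $\Gamma$ of the kernels of the retractions $G\to Q_\sigma$ has finite index, consists of even elements, and acts freely on $D$. So $D/\Gamma$ is a $3r$-dimensional classifying space for $\Gamma$. The alternating sum of the cones on a top-dimensional mod-$p$ cycle of $L$ is a non-zero $3r$-cycle in $D/\Gamma$.

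The link of any simplex of $L$, including the empty one, has no reduced rational homology above degree $2r-1$. Filtering $D/\Gamma$ by dual cones shows that $\mathrm{cd}_{\mathbb Q}\Gamma\le2r$. Finally, $L$ contains a join of $r$ circles as a full subcomplex. The corresponding subgroup of $\Gamma$ has a non-zero rational homology class in degree $2r$, again given by an alternating sum. ■

## 2. A Triangulated Pseudomanifold

We consider connected polyhedra $Y$ that are closed 3-manifolds except at finitely many *singular points*, each of which has link $\mathbb RP^2$. The orientation cover of the non-singular part extends to a double cover $\widetilde Y\to Y$ branched at the singular points. Here $\widetilde Y$ is a closed connected oriented 3-manifold. The covering involution $\iota$ reverses orientation and fixes exactly the singular points.

Let $R$ be the barycentric subdivision of a regular cell structure on $Y$. Call an edge of $R$ *special* if it joins the barycentres of a 0-cell and a 1-cell, or those of a 2-cell and a 3-cell. Each tetrahedron of $R$ is the join $e*e'$ of two special edges, and each triangle contains a special edge. So there is a connected graph $\mathcal I$ whose nodes are the special edges and whose edges are the tetrahedra. The singular points are pairwise non-adjacent vertices of $R$.

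**Lemma 2·1.** *For each even $k>0$ there are $Y$ and $R$ as above, with $k$ singular points, and a special edge $e_0$, such that:*

*a) every singular point lies in the link of $e_0$;*

*b) if $\alpha$ is a path in $\widetilde Y$ joining two singular points and lying over the closed star of $e_0$, then the cycle $\alpha-\iota\alpha$ is zero in $H_1(\widetilde Y;\mathbb Z[1/2])$.*

*Proof.* Let $Y_0$ be a connected sum, at non-singular points, of $k/2$ copies of the suspension of $\mathbb RP^2$. Choose a tree in $Y_0$ whose leaves are the singular points. Choose loops in $\widetilde Y_0$ that generate $H_1(\widetilde Y_0)$. By general position we may suppose that their images in $Y_0$ are disjoint simple closed curves that miss the tree. These curves preserve orientation, so they have solid tori as neighbourhoods. Let $E$ be the complement of the open solid tori. Form $Y$ from $Y_0$ by replacing each $S^1\times D^2$ by the product of $S^1$ and a Möbius band.

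The group $H_1(\widetilde E)$ is generated by classes carried by the boundary of $\widetilde E$. The preimage in $\widetilde Y$ of each new piece is the product of a circle and an annulus, and $\iota$ acts trivially on its first homology. So $\iota$ acts trivially on the image of $H_1(\widetilde E)$ in $H_1(\widetilde Y)$. Any cycle in $\widetilde E$ that is negated by $\iota$ therefore has order at most two in $H_1(\widetilde Y)$.

Thicken the tree to a ball $B\subset E$, tapering at the leaves, so that the singular points lie on $\partial B$. Choose a simple closed curve on $\partial B$ through all of them. Span it by a disc $f$ that divides $B$ into two balls $B^+$ and $B^-$. Triangulate the complement of the interior of $B$, with the curve as a subcomplex and the singular points as vertices. Adding the cells $f$, $B^+$ and $B^-$ gives a regular cell structure on $Y$. Let $e_0$ join the barycentres of $f$ and $B^+$. Its link is $\partial f$, and its star lies in $B$. ■

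We shall subdivide each special edge $e$ into a path $P_e$, whose interior vertices we call *new*. Each tetrahedron $e*e'$ then becomes the join $P_e*P_{e'}$. The resulting complex $L$ is flag, because subdividing an edge preserves this property.

By a *grid* we now mean a copy of the set $\{1,\dots,5\}^6$. A *line* in a grid is a set of five points that differ in only one coordinate. A grid has $n=5^6$ points and $m=6n/5$ lines; what matters is that $m>n$. We shall partition the vertices of $L$ into *blocks*, each of which is a grid or a single vertex.

A *tie* is a pair $(u,T)$, where $T$ is a line in some block and $u$ is a vertex adjacent in $L$ to every vertex of $T$. Given a set of ties, the *block graph* has the blocks as nodes, and for each tie $(u,T)$ an edge joining the blocks that contain $u$ and $T$.

**Lemma 2·2.** *For suitable $k$, there are a subdivision $L$ of $R$ as above, a partition into blocks, a set of ties, and a spanning tree $\mathcal T$ of $\mathcal I$, with the following properties.*

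*1) The singular vertices are partitioned into grids, as are the new vertices of each $P_e$. Every other vertex is a block by itself. No two vertices of a block are adjacent.*

*2) Each line occurs in at most one tie. The block graph has no cycle of length less than five.*

*3) The new vertices can be ordered so that each new vertex of $P_e$ is tied either to a line of earlier vertices in some $P_{e'}$, with $e'$ adjacent to $e$ in $\mathcal T$, or (when $e=e_0$) to a line of singular vertices.*

*4) Each non-singular vertex of $R$ is tied to a line of new vertices.*

*5) Each tetrahedron not in $\mathcal T$ can be written as $e*e'$, where $P_{e'}$ contains a line all of whose vertices are tied to lines in $P_e$.*

*Proof.* We add blocks and ties one at a time, in such a way that no block is involved in more than $d=m+n+5$ ties. At most $\Lambda=md^4$ lines then lie in blocks within distance three of any given block. Hence, given a vertex $u$ and more than $\Lambda$ unused lines in its link, we can tie $u$ to one of them without violating 2).

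Put $s_0=6(\Lambda+n)+25$. Suppose that we have $s\ge s_0$ unused lines in the link of a special edge $e$. We can then place $\lfloor(s-\Lambda)/n\rfloor$ new grids on $e$, and tie each of their vertices to one of these lines. Call this a *step at $e$*. It creates at least two grids, and the number of lines in the new grids is at least
$$\tfrac65(s-\Lambda-n)\ \ge\ s+5 .$$

Choose an even multiple $k$ of $n$ with $mk/n\ge s_0$. Take $R$ from lemma 2·1, and partition its singular vertices into grids. Let $\mathcal T$ be any spanning tree of $\mathcal I$, and let $e_0,e_1,e_2,\dots$ be a walk that tours $\mathcal T$ repeatedly. Make a step at $e_0$ using the lines of singular vertices. Then make a step at each $e_i$ in turn, using the lines just created on $e_{i-1}$. This gives 3).

After a step at $e$ we can spare five of the new lines for one of the following tasks.

- Tie a given non-singular vertex of $R$ in the link of $e$ to a line.
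- For a given tetrahedron $e*e'$ not in $\mathcal T$, take a grid on $e'$ that has not yet been used for this purpose, and tie each vertex of one of its lines to a line on $e$.

Every vertex of $R$ lies in the link of a special edge, and each tour adds grids to every special edge. So after finitely many tours we can achieve 4) and 5), and we stop. Each special edge carries at least two grids. Arrange its new vertices along it by taking them from these grids in rotation, so that 1) holds. ■

From now on $L$ is this complex, and $\Theta$ is the graph formed by the edges $ut$, where $(u,T)$ is a tie and $t\in T$. We put $G=G(L,\Theta)$ and $D=D(L,\Theta)$.

**Lemma 2·3.** *$G$ is hyperbolic.*

*Proof.* By proposition 1·4 it suffices to show that $\Theta$ has no 4-cycle. Any 4-cycle projects to a closed walk in the block graph. By 2) it has two opposite vertices $x$ and $x'$ in the same block. Let $y$ be either of the other two vertices. Two blocks are joined by at most one tie, so $xy$ and $x'y$ come from the same tie $(y,T)$, and $T$ contains $x$ and $x'$. Two points lie on at most one line, and each line is used at most once. So there is only one such $y$, which is a contradiction. ■

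The vertices of a line $T$ are pairwise non-adjacent in $L$. They therefore generate a retract $W_T$ of $G$ that is a free product of five groups of order two.

**Lemma 2·4.** *$G$ has a normal subgroup $\Gamma$ of finite index that acts freely on $D$ and contains an odd element of $W_T$ for every line $T$.*

*Proof.* Let $r_T$ be the product of the five elements of $T$ in some order. It suffices to find, for each simplex $\sigma$, a homomorphism $G\to Q_\sigma$ that is the identity on $Q_\sigma$ and kills every $r_T$. We may then take $\Gamma$ to be the intersection of the kernels.

The vertices of $\sigma$ lie in distinct blocks. For each $v\in\sigma$ we shall choose a subset $C_v$ of the block of $v$, containing $v$, such that:

(i) $C_v$ meets every line in an even number of points;

(ii) if $vw\notin\Theta$, then no edge of $\Theta$ joins $C_v$ to $C_w$.

Suppose that $vw\notin\Theta$ and that the blocks of $v$ and $w$ are joined by a tie $(u,T)$. Say that $T$ is in the block of $v$ and $u$ is in the block of $w$. If $u\neq w$, we forbid $C_w$ to contain $u$. If $u=w$ then $v\notin T$, and we forbid $C_v$ to meet $T$. These conditions imply (ii), and each $C_v$ is subject to at most three of them.

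If $v$ is a block by itself, take $C_v=\{v\}$. Otherwise write $v=(v_1,\dots,v_6)$. Each forbidden set lies in a coordinate hyperplane $\{x_i=a\}$ with $a\ne v_i$. Each coordinate has five values, so we may choose $v_i'\ne v_i$ different from all the forbidden values. Then $C_v=\prod_i\{v_i,v_i'\}$ has the required properties.

Now send each element of $C_v$ to $v$, and all other generators to 1. A simplex of $L$ contains at most one vertex of each $C_v$, so by (ii) this assignment restricts to a morphism on every simplex. By lemma 1·1 it defines a homomorphism $G\to Q_\sigma$, and by (i) this kills each $r_T$. ■

Thus $\Gamma$ is a torsion-free hyperbolic group, and we may take $\mathrm B\Gamma=D/\Gamma$. Every triangle of $L$ lies in two tetrahedra and every vertex group has order two. So each 3-cube of $D$ lies in exactly two 4-cubes, and
$$H_4(\mathrm B\Gamma;\mathbb F_2)\neq0.\tag{1}$$

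## 3. Vanishing of the Third Homology Group

**Proposition 3·1.** *Let $V$ be a $\mathbb Z[1/2]G$-module such that, for each line $T$, the only vector negated by every element of $T$ is zero. Then $H_j(C_*(D)\otimes_GV)=0$ for $j\ge3$.*

*Proof.* We first rewrite these groups in terms of cochains on the double cover $\widetilde L$.

The dual cones of the non-empty simplices of $L$ are cells, except for the cones on $\mathbb RP^2$ at the singular vertices. Let $Y'\subset Y$ be the union of those that are cells. Let $D'\subset D$ be the union of the translates of the cone on $Y'$. Then $D$ is obtained from $D'$ by attaching cones on $\mathbb RP^2$ and cones on its suspension. Since $\mathbb RP^2$ is $\mathbb Z[1/2]$-acyclic and the stabilisers are 2-groups, we may use $D'$ in place of $D$.

The cells of $D'$ are the cone points, the translates of the cones on the cells of $Y'$, and the translates of those cells. The first two kinds are permuted freely. The cell dual to $\sigma$ is fixed pointwise by its stabiliser $Q_\sigma$. So, modulo the cone points, $C_*(D')\otimes_GV$ is the mapping cone of a surjection
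$$C_*(Y')\otimes V\longrightarrow\bigoplus_\sigma V_{Q_\sigma},$$
where $\sigma$ runs over the simplices dual to the cells of $Y'$. If $A_*$ is the kernel, then
$$H_j(C_*(D)\otimes_GV)\cong H_{j-1}(A_*)\qquad\text{for } j\ge2.$$

Poincaré duality in $\widetilde Y$ identifies $C_i(Y')\otimes V$ with the simplicial $(3-i)$-cochains on $\widetilde L$, with constant coefficients $V$, that are negated by $\iota$. We call such cochains *anti-invariant*. Under this identification, $A_*$ consists of the anti-invariant cochains whose value on each simplex over $\sigma$ is annihilated by the sum of the elements of $Q_\sigma$.

An anti-invariant constant function is zero, so $H_3(A_*)=0$. It remains to show that $H_2(A_*)=0$. We use the same letter for a vertex of $\widetilde L$ and for the generator of $G$ below it. Let $c$ be a cycle in $A_2$. Then $c$ is an anti-invariant 1-cocycle, and
$$(1+t)(1+u)\,c(t,u)=0\qquad\text{whenever } tu \text{ lies over an edge of }\Theta.\tag{2}$$

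Call a function $\varphi$ on the vertices of a subcomplex of $\widetilde L$ a *potential* if $\delta\varphi=c$ on that subcomplex. Say that $\varphi$ is *normal at $u$* if $(1+u)\varphi(u)=0$. We must find an anti-invariant potential on $\widetilde L$ that is normal at every vertex.

The key observation is the following.

> $(*)$ Let $\varphi$ be a potential on a lift of the five edges of a tie $(u,T)$. If $\varphi$ is normal at each $t\in T$, then it is normal at $u$.

Indeed $t$ and $u$ commute, so (2) gives
$$(1+t)(1+u)\varphi(u)=(1+u)(1+t)\varphi(t)=0\qquad\text{for all }t\in T.$$
Thus $(1+u)\varphi(u)$ is negated by every element of $T$, and is zero.

Choose a lift $\tilde e$ of each special edge, so that edges adjacent in $\mathcal T$ lie in a common tetrahedron of $\widetilde R$. Write $P_{\tilde e}$ for the lifted path. For $p\in P_{\tilde e_0}$ and a singular vertex $a$, put $\varphi_{\tilde e_0}(p)=c(a,p)$.

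This does not depend on $a$. For let $\alpha$ be the path from $a$ through $p$ to another singular vertex $a'$. By anti-invariance and lemma 2·1 b),
$$2\big(c(a,p)-c(a',p)\big)=c(\alpha-\iota\alpha)=0.$$
So $\varphi_{\tilde e_0}$ is a potential on $P_{\tilde e_0}$, and it remains a potential when extended by zero to the singular vertices.

A potential on a special edge extends uniquely over any tetrahedron that contains it. Following $\mathcal T$, we obtain a potential $\varphi_{\tilde e}$ on each $P_{\tilde e}$. By $(*)$ and induction along the order of lemma 2·2 3), these potentials are normal at all new vertices. On the other lift of $e$ we use $-\varphi_{\tilde e}\circ\iota$, which is again a potential that is normal at all new vertices.

We claim that for every tetrahedron of $\widetilde R$, the functions on its two special edges together form a potential. For tetrahedra over $\mathcal T$ this holds by construction. Any other tetrahedron lies over some $e*e'$ as in lemma 2·2 5), so that there is a line $T\subset P_{e'}$ whose vertices are tied to lines in $P_e$. Extend the potential on the lift of $P_e$ to a potential $\psi$ on the tetrahedron. By $(*)$, $\psi$ is normal at each $t\in T$. On the lift of $P_{e'}$, it differs from the potential already defined there by a constant $v\in V$. Both are normal at each $t\in T$, so $(1+t)v=0$ for all $t\in T$. Hence $v=0$, which proves the claim.

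Two tetrahedra with a common triangle have a common special edge, so their potentials agree on that triangle. The link of each vertex of $\widetilde R$ is a 2-sphere, so all the tetrahedra containing a vertex assign it the same value. We obtain an anti-invariant potential $\varphi$ on $\widetilde L$.

It vanishes at the singular vertices, since they are fixed by $\iota$, and it is normal at the new vertices. By $(*)$ and lemma 2·2 4), it is normal at the remaining vertices too. So $\varphi\in A_3$, and $c$ is its boundary. ■

## 4. The Final Quotient

We shall use the following two results. The first is due to I. Kapovich [IK]: *every non-cyclic subgroup of a torsion-free hyperbolic group contains a free subgroup of rank two that is quasiconvex and malnormal in the whole group.* The second is the Dehn filling theorem, in the form below.

**Theorem 4·1** (Osin [Os], Groves and Manning [GM], Sun [Su]). *Let $\{P_i\}$ be a finite malnormal family of quasiconvex subgroups of a hyperbolic group $K$, and let $S$ be a finite subset of $K$. There is a finite set $\Phi\subset K\setminus\{1\}$ with the following property. Let $N_i$ be normal subgroups of the $P_i$ that avoid $\Phi$, and let $N$ be the normal closure of their union. Then:*

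*a) $S$ and each $P_i/N_i$ embed in $K/N$;*

*b) if each $P_i/N_i$ is hyperbolic, so is $K/N$;*

*c) $N$ is the free product of the groups $hN_ih^{-1}$, where for each $i$ the element $h$ runs over a suitable left transversal to $P_iN$ in $K$.*

The theorem is stated in those papers for relatively hyperbolic groups. It applies here because $K$ is hyperbolic relative to such a family [Bo].

As in [PS], part c) gives a classifying space for $K/N$. Form a space by attaching to $\mathrm BK$ each $\mathrm B(P_i/N_i)$ along $\mathrm BP_i$. Its universal cover is obtained from $\mathrm BN$ by attaching a contractible space along one copy of $\mathrm BN_i$ for each factor in c). By the Mayer–Vietoris sequence this cover is acyclic, and so it is contractible.

**Lemma 4·2.** *Let $K$ be a torsion-free hyperbolic group, $H$ a non-abelian subgroup, $g$ an element of $K$, and $S$ a finite subset. There is a torsion-free hyperbolic quotient $\overline K$ of $K$ such that:*

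*a) $S$ embeds in $\overline K$;*

*b) the image of $g$ lies in the image of $H$;*

*c) a classifying space for $\overline K$ is obtained from $\mathrm BK$ by attaching finitely many cells of dimensions one and two.*

*Proof.* We may suppose that $g\notin H$. A free group of rank two contains a malnormal subgroup of rank four. So by Kapovich's theorem, $H$ contains a subgroup $F*F'$ that is quasiconvex and malnormal in $K$, where $F$ and $F'$ are free of rank two. In the hyperbolic group $K*\langle t\rangle$, consider the quasiconvex subgroups
$$P_1=F*\langle t\rangle\qquad\text{and}\qquad P_2=F'*\langle tg\rangle .$$

We check that they form a malnormal family. The Bass–Serre tree has an edge $h$ from $hK$ to $htK$ for each $h\in K*\langle t\rangle$, and edge stabilisers are trivial. The edges in $P_i$ form a subtree $Z_i$, on whose vertices $P_i$ acts transitively. Distinct translates of the same $Z_i$ have no edge in common.

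For $\gamma\in K$, the outgoing edges at the vertex $K$ that are common to $Z_1$ and $\gamma Z_2$ correspond to $F\cap\gamma F'$. The common incoming edges correspond to $F\cap\gamma F'g^{-1}$. Each of these sets has at most one element, and they cannot both be non-empty because $g\notin FF'$. So any two distinct translates of the $Z_i$ share at most one edge.

An element preserving both translates therefore fixes an edge, or fixes a vertex common to both. In the first case it is trivial. In the second it is trivial because $\{F,F'\}$ is a malnormal family in $K$.

Now let $\Phi$ be given by theorem 4·1. Any finite set of non-trivial elements of $F*\langle t\rangle$ survives under some retraction onto $F$ [Ba]. So there are $w\in F$ and $w'\in F'$ such that the kernels of the retractions
$$P_1\to F,\quad t\mapsto w\qquad\text{and}\qquad P_2\to F',\quad tg\mapsto w'$$
avoid $\Phi$. The resulting group $\overline K$ is a hyperbolic quotient of $K$, in which $S$ embeds and $g=w^{-1}w'$.

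Each $\mathrm B(P_i/N_i)$ is obtained from $\mathrm BP_i$ by attaching one 2-cell. So attaching two 2-cells to $\mathrm BK\vee S^1$ gives a classifying space for $\overline K$. Since $K$ has a finite-dimensional classifying space, so does $\overline K$, which is therefore torsion-free. ■

*Proof of theorem A.* Let $\Gamma$ be as in lemma 2·4. Let $H_1,\dots,H_q$ be the subgroups $\Gamma\cap g^{-1}W_Tg$, where $T$ runs over the lines and $g$ over a transversal to $\Gamma$ in $G$. Each $H_i$ contains an odd element $h_i$, and its subgroup $H_i^+$ of even elements is a non-abelian free group.

Apply lemma 4·2 $q$ times. At the $i$th stage, force the image of $h_i$ into the image of $H_i^+$, choosing $S$ so that the images of all the $H_j^+$ remain non-abelian. We obtain a torsion-free hyperbolic group $\Pi=\Gamma/N$, where $N$ contains an odd element of every $H_i$.

The space $\mathrm B\Pi$ is obtained from $D/\Gamma$ by attaching finitely many cells of dimensions one and two. So it is a finite 4-dimensional complex, and for every $\Pi$-module $M$,
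$$H_j(\mathrm B\Pi;M)\cong H_j(\mathrm B\Gamma;M)\qquad\text{for }j\ge3.\tag{3}$$
By (1), $H_4(\mathrm B\Pi;\mathbb F_2)\ne0$. Hence $\mathrm{cd}_{\mathbb F_2}\Pi=\mathrm{cd}_{\mathbb Z}\Pi=4$.

Now let $M$ be a $\mathbb Z[1/2]\Pi$-module, and put
$$V=\mathbb ZG\otimes_{\mathbb Z\Gamma}M=\bigoplus_g g\otimes M,$$
where $g$ runs over the transversal. Suppose that $v\in V$ is negated by every element of a line $T$. For each $g$ there is an odd element $r\in W_T\cap\Gamma$ with $g^{-1}rg\in N$. This element preserves each summand of $V$ and acts trivially on $g\otimes M$, but it negates $v$. So the component of $v$ in $g\otimes M$ is zero, and hence $v=0$.

Thus proposition 3·1 applies to $V$. Together with (3), it gives
$$H_j(\mathrm B\Pi;M)\cong H_j(C_*(D)\otimes_\Gamma M)\cong H_j(C_*(D)\otimes_GV)=0\qquad\text{for }j\ge3 .$$
So $\Pi$ has homological dimension at most two over $\mathbb Z[1/2]$. For a group with a finite classifying space, homological and cohomological dimension agree [Bi], and so $\mathrm{cd}_{\mathbb Z[1/2]}\Pi\le2$. Finally, $\Pi$ is torsion-free and is not free, so $\mathrm{cd}_{\mathbb Q}\Pi\geq2$ by [Du]. ■

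**Remarks.** The group $\Pi$ has dimension two over every field of characteristic other than 2. Its direct powers have $\mathrm{cd}_{\mathbb Q}=2r$ and $\mathrm{cd}_{\mathbb Z}=4r$.

The prime 2 is essential to the argument, because the odd relators act by $-1$ on the classes that we kill and must leave the fundamental class alone. I have not found an analogue of theorem A at odd primes. Nor does the method decide whether a torsion-free group of rational dimension two can have integral dimension five or more.

## References

[Ba] G. Baumslag, On generalised free products, *Math. Z.* **78** (1962) 423–438.

[Be] M. Bestvina, The virtual cohomological dimension of Coxeter groups, in *Geometric Group Theory, Vol. 1*, L.M.S. Lecture Notes **181** (1993) 19–23.

[BM] M. Bestvina and G. Mess, The boundary of negatively curved groups, *J. Amer. Math. Soc.* **4** (1991) 469–481.

[Bi] R. Bieri, *Homological Dimension of Discrete Groups*, Queen Mary College Mathematical Notes, 1981.

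[Bo] B. H. Bowditch, Relatively hyperbolic groups, *Internat. J. Algebra Comput.* **22** (2012) 1250016.

[BH] M. R. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer Verlag, 1999.

[Da] M. W. Davis, Groups generated by reflections and aspherical manifolds not covered by Euclidean space, *Ann. of Math.* **117** (1983) 293–324.

[DL] W. Dicks and I. J. Leary, On subgroups of Coxeter groups, in *Geometry and Cohomology in Group Theory*, L.M.S. Lecture Notes **252** (1998) 124–160.

[Dr1] A. N. Dranishnikov, Boundaries of Coxeter groups and simplicial complexes with given links, *J. Pure Appl. Algebra* **137** (1999) 139–151.

[Dr2] A. N. Dranishnikov, Cohomological dimension of Markov compacta, *Topology Appl.* **154** (2007) 1341–1358.

[Du] M. J. Dunwoody, Accessibility and groups of cohomological dimension one, *Proc. London Math. Soc.* **38** (1979) 193–215.

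[Ge] A. Genevois, Hyperbolicities in CAT(0) cube complexes, *Enseign. Math.* **65** (2019) 33–100.

[GM] D. Groves and J. F. Manning, Dehn filling in relatively hyperbolic groups, *Israel J. Math.* **168** (2008) 317–429.

[JS] T. Januszkiewicz and J. Świątkowski, Hyperbolic Coxeter groups of large dimension, *Comment. Math. Helv.* **78** (2003) 555–583.

[IK] I. Kapovich, A non-quasiconvexity embedding theorem for hyperbolic groups, *Math. Proc. Cambridge Philos. Soc.* **127** (1999) 461–486.

[MK] M. Kapovich, *Problems on boundaries of groups and Kleinian groups*, problem list, 2007.

[Le] I. J. Leary, *The Cohomology of Certain Groups*, dissertation, 1992; arXiv:0711.5020.

[Ol] A. Yu. Olshanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, *Internat. J. Algebra Comput.* **3** (1993) 365–409.

[Os] D. V. Osin, Peripheral fillings of relatively hyperbolic groups, *Invent. Math.* **167** (2007) 295–326.

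[PS] N. Petrosyan and B. Sun, Cohomology of group theoretic Dehn fillings II, *Adv. Math.* **437** (2024).

[Su] B. Sun, Cohomology of group theoretic Dehn fillings I: Cohen–Lyndon type theorems, *J. Algebra* **542** (2020) 277–307.
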